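\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\pd}{\partial}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\hphi}{\hat\varphi}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\numberwithin{theorem}{subsection}

\title[Non-convex singularities]{Non-convex singularities in mean convex curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Huisken--Sinestrari and White showed that a mean convex solution of mean curvature flow is asymptotically convex at its singularities. We show that this theorem does not extend to anisotropic mean curvature flow in any dimension \(n\geq3\), nor to the flow by any power \(H^\alpha\), \(\alpha>1\), once the dimension is large. In high dimensions an arbitrarily small anisotropy is enough.

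Our examples are closed embedded mean convex solutions that pass through a minimal cone at a single point of space-time and are smooth again afterwards. We find the exact blow-up rate on both sides of the singular time. The same construction gives closed solutions of inverse mean curvature flow in \(\R^{n+1}\), \(n\geq 7\), whose second fundamental form blows up in finite time.
\end{abstract}

\maketitle

\section{Introduction}

Let \(F\) be a norm on \(\R^{n+1}\) that is smooth away from the origin and uniformly elliptic, i.e.~\(D^2F(\nu)\) is positive definite on \(\nu^\perp\). A closed hypersurface \(M\) with outward normal \(\nu\) has \(F\)-mean curvature \(H_F=\operatorname{div}_M DF(\nu)\), and we call it \emph{mean convex} if \(H_F>0\). We consider mean convex hypersurfaces \(M_t\) that move by
\begin{equation}\label{eq-flow}
  \frac{\pd X}{\pd t}=-\sgn(\alpha)\,\beta(\nu)\,H_F^{\alpha}\,\nu, \tag{CF}
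\end{equation}
where \(\alpha\neq0\) and the mobility \(\beta\) is a smooth positive function on the sphere. For \(\alpha=1\) this is anisotropic mean curvature flow. For the Euclidean norm and \(\beta=1\) it is the flow by powers of the mean curvature, which includes mean curvature flow (\(\alpha=1\)) and inverse mean curvature flow (\(\alpha=-1\)).

For mean curvature flow the singularities of mean convex solutions are well understood. The ratio \(|A|/H\) stays bounded \cite{Hu}. For each \(\eta>0\) the smallest principal curvature satisfies the \emph{convexity estimate}
\[
  A_{\min}\geq-\eta H-C_\eta ,
\]
so that all blow-up limits are convex (Huisken--Sinestrari \cite{HS}, White \cite{Wh}). Every point is touched from both sides by balls of radius \(c/H\) \cite{SW,An12}, and the arrival time is twice differentiable \cite{CM}.

Convexity estimates have since been proved for several classes of isotropic speeds that are homogeneous of degree one \cite{ALM1,ALM2,BH,Ly}, and for a speed that grows like \(H/\log H\) \cite{AS}. This leaves out two of the most studied generalizations of mean curvature flow, namely the anisotropic flow and the flow by \(H^\alpha\). For both there is a theory of convex solutions \cite{An01,Sch05} and of weak mean convex solutions \cite{CN,Sch08}. Whether their mean convex singularities are convex has, to our knowledge, remained open.

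There is a related question for inverse mean curvature flow. A closed solution stays smooth as long as \(H\) has a positive lower bound \cite{HI}, and one may ask whether \(|A|\) can blow up when this bound is lost. Harvie \cite{Ha} proved that it cannot for rotationally symmetric embedded tori in \(\R^3\).

\smallskip
Without mean convexity, mean curvature flow does have singularities at which \(|A|\gg|H|\). Vel\'azquez \cite{Ve} constructed solutions that collapse onto the Simons cone through shrinking copies of Alencar's minimal hypersurface \cite{Al}, and Stolarski \cite{St} showed that some of them have bounded mean curvature. Angenent, Daskalopoulos and Sesum \cite{ADS} continued these solutions past the singular time. We take two ideas from \cite{ADS}. The first is that the speed solves the linearized equation, and can be compared with the positive Jacobi field that comes from dilating the Alencar surface. The second is to resolve the singular hypersurface by implanting a small Alencar neck and letting its size tend to zero.

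\smallskip
Here we apply these ideas to solutions whose speed has one sign. If the Jacobi field decays like \(|X|^{-\mu}\), then we find that a mean convex solution of \eqref{eq-flow} can cross the cone whenever \(\mu/\alpha<1\). In the Euclidean case \(\mu>1\), which excludes mean curvature flow, but only narrowly: \(\mu\to1\) as \(n\to\infty\). For anisotropic norms \(\mu\) can be small even in \(\R^4\).

Our proof differs from that in \cite{ADS} in that we construct barriers only for the speed, and recover the hypersurface from its speed by integrating an ordinary differential equation. Neither the singular time nor the size of the neck has to be prescribed, and no shooting argument is needed.

\smallskip
Anisotropic minimizing cones in \(\R^4\) were found by Morgan \cite{Mo}. Mooney and Yang \cite{MY1,MY2} constructed the associated foliations, including slowly decaying ones, and our phase plane argument in the appendix is a version of theirs. Type II blow-up driven by the lowest mode at a singular steady state is known for the harmonic map flow in high dimensions \cite{Bi,BS}. D\'avila, del Pino and Wei \cite{DPW} recently constructed mean convex translating graphs that are not convex; by \cite{HS,Wh} these are not blow-up limits of closed mean convex flows.

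Our method gives no information on the anisotropic flow of surfaces in \(\R^3\), on isotropic flows with \(n\leq6\), or on isotropic flows with \(0<\alpha\leq\mu_n\), where \(\mu_n\) is given in \eqref{eq-mun}.

\subsection{Outline}
Let \(p,q\geq1\) and \(n=p+q+1\), and write \(X=(X',X'')\in\R^{p+1}\times\R^{q+1}\). We assume throughout that \(F\), \(\beta\), and all hypersurfaces are invariant under \(O(p+1)\times O(q+1)\). Thus \(F(\xi)=f(|\xi'|,|\xi''|)\), where \(f\) is a uniformly elliptic norm on \(\R^2\) that is even in each variable. Put
\[
  \varphi(P)=f(P,1),\qquad \hphi(P)=\varphi(P)-P\varphi'(P),\qquad
  G(P)=\frac{p\,\varphi'(P)}{q\,\hphi(P)} .
\]
Then \(\varphi''>0\), \(\hphi>0\), and
\begin{equation}\label{eq-Gprime}
  G'=\frac{p\,\varphi\varphi''}{q\,\hphi^2}>0 .
\end{equation}
The function \(G\) maps \((0,\infty)\) onto itself, so there is a unique \(\ell>0\) with \(\ell G(\ell)=1\). The cone
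\[
  \cC=\{|X''|=\ell|X'|\}
\]
has \(H_F=0\). We define an increasing function \(\Pi\), with \(\Pi(1)=1\), and a number \(\kappa>0\) by
\[
  \Pi\bigl(\ell G(P)\bigr)=P/\ell,\qquad \kappa=\Pi'(1).
\]
Exchanging \(X'\) and \(X''\) replaces \((p,q,\Pi)\) by \((q,p,\Pi^*)\), where \(\Pi^*(g)=1/\Pi(1/g)\). This does not change \(\kappa\).

We call \(F\) \emph{admissible} if there are \(\theta\in(0,1)\) and \(c>0\) such that
\begin{equation}\label{eq-adm}
  \theta\bigl(p+qg\Pi(g)\bigr)\bigl(g^{\theta-1}-1\bigr)-\bigl(1-g^\theta\Pi(g)\bigr)\geq c\,(1-g)
  \qquad(0<g<1),
\end{equation}
and if such an inequality also holds for \((q,p,\Pi^*)\). We will see that
\begin{equation}\label{eq-mu}
  \mu(n-2-\mu)=(n-1)\kappa
\end{equation}
then has two distinct positive roots. The smaller root \(\mu\) is the \emph{exponent} of \(F\). The following examples are verified in \S\ref{sec-examples}.

\begin{lemma}\label{lem-examples}
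\textup{(a)} For all \(p,q\geq1\) and \(\mu\in(0,\frac1{20}]\) there is an admissible norm with exponent \(\mu\).

\textup{(b)} Let \(0<\varepsilon<\frac17\) and \(|p-q|\leq1\). For all large \(n\) the norm
\begin{equation}\label{eq-Feps}
  F_\varepsilon(\xi)=|\xi|+\varepsilon\,\frac{(|\xi'|^2-|\xi''|^2)^2}{|\xi|^3}
\end{equation}
is admissible, and its exponent tends to \(1/(1+8\varepsilon)\) as \(n\to\infty\).

\textup{(c)} For \(p,q\geq3\) the Euclidean norm is admissible, with exponent
\begin{equation}\label{eq-mun}
  \mu_n=\tfrac12\bigl(n-2-\sqrt{n^2-8n+8}\,\bigr).
\end{equation}
Here \(\mu_7=2\), and \(\mu_n\) decreases to \(1\).
\end{lemma}

We write \(a\asymp b\) if \(a/b\) lies between two positive constants.

\subsection{Main Theorem}\itshape
Let \(F\) be admissible with exponent \(\mu\), let \(\beta\) be any invariant mobility, and let \(\alpha\neq0\) satisfy
\[
  \gamma:=1-\frac\mu\alpha>0 .
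\]
Then there are times \(0<T<T'\) and compact hypersurfaces \(M_t\subset\R^{n+1}\), \(0\leq t\leq T'\), with the following properties.
\begin{enumerate}
\item[(i)] For \(t\neq T\), \(M_t\) is smooth, closed, embedded and mean convex. The family solves \eqref{eq-flow} and is smooth away from the space-time point \((0,T)\). The tangent cone of \(M_T\) at the origin is \(\cC\).
\item[(ii)] For \(t\neq T\) the distance \(\lambda(t)=\dist(0,M_t)\) and the curvatures satisfy
\[
  \lambda(t)\asymp|T-t|^{\frac1{1+\mu}},\qquad
  \max_{M_t}|A|\asymp\frac1{\lambda(t)},\qquad
  H_F\asymp|X|^{-\mu/\alpha}\ \text{ on }M_t .
\]
\item[(iii)] As \(t\nearrow T\), and as \(t\searrow T\), the hypersurfaces \(\lambda(t)^{-1}M_t\) converge in \(C^2_{\rm loc}\). The two limits are smooth, complete and non-convex, have \(H_F=0\), and are asymptotic to \(\cC\) from opposite sides.
\item[(iv)] At the points of \(M_t\) closest to the origin one has
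\[
  -A_{\min}\asymp\frac1{\lambda(t)},\qquad
  -\frac{A_{\min}}{H_F}\asymp\lambda(t)^{-\gamma}\to\infty\qquad(t\to T).
\]
\end{enumerate}
If \(\alpha>0\), then \(M_t\) is a sphere for \(t<T\) and is diffeomorphic to \(S^p\times S^{q+1}\) for \(t>T\). If \(\alpha<0\), then it changes from \(S^{p+1}\times S^q\) to a sphere.
\upshape\medskip

Together with Lemma~\ref{lem-examples} this answers the questions above.

\begin{corollary}[Anisotropic mean curvature flow]\label{cor-aniso}
For every \(n\geq3\) and \(\mu\in(0,\frac1{20}]\) there is a smooth uniformly elliptic norm \(F\) on \(\R^{n+1}\) with the following property. For every invariant mobility, in particular for \(\beta=1\) and \(\beta=F\), some embedded mean convex sphere evolves by \eqref{eq-flow}, with \(\alpha=1\), up to a first singular time \(T\), and
\[
  \max|A|\asymp(T-t)^{-\frac1{1+\mu}},\qquad \max H_F\asymp(T-t)^{-\frac\mu{1+\mu}} .
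\]
On this solution the bound \(|A|\leq CH_F\), the convexity estimate, and both interior and exterior noncollapsing fail. The arrival time is not twice differentiable, and is not \(C^{1,a}\) for any \(a>\mu\).

For each \(\varepsilon\in(0,\frac17)\) and all large \(n\), the same holds for the norm \(F_\varepsilon\), with some \(\mu<1\).
\end{corollary}

\begin{corollary}[Powers of the mean curvature]\label{cor-power}
If \(n\geq7\) and \(\alpha>\mu_n\), then the convexity estimate fails for the flow by \(H^\alpha\) of some embedded mean convex sphere in \(\R^{n+1}\). This includes every \(\alpha>2\) for all \(n\geq7\), and every \(\alpha>1\) for all large \(n\).
\end{corollary}

\begin{corollary}[Inverse mean curvature flow]\label{cor-imcf}
For every \(n\geq7\) there is a closed embedded solution of inverse mean curvature flow in \(\R^{n+1}\), defined for \(0\leq t<T<\infty\), with bounded mean curvature and with \(\max|A|\asymp(T-t)^{-1/(1+\mu_n)}\).
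\end{corollary}

In section~\ref{sec-formal} we derive the equations and explain the rate. The barriers are constructed in section~\ref{sec-barriers} and the solution in section~\ref{sec-existence}. The curvature estimates are collected in section~\ref{sec-curvature}, and the appendix treats the stationary equation.

\section{Formal asymptotic expansion of the profile}\label{sec-formal}

\subsection{The profile and its speed}
Near the origin our hypersurfaces are graphs \(|X''|=u(x,t)\), \(x=|X'|\), with \(u\) positive, smooth and even in \(x\). As the boundary of \(\{|X''|<u\}\), such a graph has \(H_F=-\cH[u]\), where
\begin{equation}\label{eq-H}
  \cH[u]=\varphi''(u_x)u_{xx}+\frac px\varphi'(u_x)-\frac qu\hphi(u_x).
\end{equation}
As the boundary of \(\{|X''|>u\}\) it has \(H_F=\cH[u]\). In both cases \eqref{eq-flow} becomes
\begin{equation}\label{eq-u}
  u_t=\iota h,\qquad h=m(u_x)\,\bigl|\cH[u]\bigr|^\alpha,\qquad \iota=\sgn\bigl(\alpha\cH[u]\bigr),
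\end{equation}
where \(m(u_x)=\beta\sqrt{1+u_x^2}\) is a smooth, even, positive function of the slope. We call \(h>0\) the \emph{speed}. The sign \(\iota=\pm1\) is constant on a mean convex solution.

The linearization of \(\cH\) at \(u\) is
\begin{equation}\label{eq-L}
  L_u\eta=\varphi''\eta_{xx}+\Bigl(\varphi'''u_{xx}+\frac{p\varphi''}x+\frac{qu_x\varphi''}u\Bigr)\eta_x+\frac{q\hphi}{u^2}\eta ,
\end{equation}
where \(\varphi\) and its derivatives are evaluated at \(u_x\). Differentiating \eqref{eq-u} in time we get \(\cL h=0\), where
\begin{equation}\label{eq-cL}
  \cL\eta:=\eta_t-D\,L_u\eta-\iota\,\frac{m'}{m}\,h\,\eta_x,\qquad D=\frac{|\alpha|\,h}{|\cH[u]|}>0 .
\end{equation}

We will also write \eqref{eq-H} as a first order system. Let
\[
  s=\log x,\qquad g=\ell G(u_x),\qquad Q=\frac{\ell x}u,\qquad Y=(g,Q).
\]
Using \eqref{eq-Gprime} and \(p\varphi/\hphi=p+qPG(P)\), we find
\begin{equation}\label{eq-system}
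  Y_s=V(Y)+x\,\cH[u]\,E(Y),
\end{equation}
where
\[
  V(Y)=\Bigl(\bigl(p+qg\Pi(g)\bigr)(Q-g),\ Q\bigl(1-\Pi(g)Q\bigr)\Bigr),\qquad
  E(Y)=\Bigl(\frac{\ell p\varphi}{q\hphi^2},\,0\Bigr).
\]
The cone \(\cC\) corresponds to the zero \((1,1)\) of \(V\).

\subsection{Inner variables}
Let \(\lambda(t)=u(0,t)\) be the radius of the neck, and put
\[
  z=\frac x\lambda,\qquad \jz=\sqrt{1+z^2},\qquad \rho=\lambda\jz=\sqrt{\lambda^2+x^2}.
\]
For bounded \(z\) we expect \(u\) to be close to \(W_\lambda(x)=\lambda W(x/\lambda)\), where \(W\) is the analogue of Alencar's solution. In \S\ref{sec-alencar} we prove:

\begin{lemma}\label{lem-W}
Let \(F\) be admissible. Then \eqref{eq-mu} has two distinct positive roots \(\mu<n-2-\mu\), and \(DV(1,1)\) has eigenvalues \(-1-\mu\) and \(-(n-1-\mu)\). The problem
\[
  \cH[W]=0,\qquad W(0)=1,\qquad W'(0)=0
\]
has a smooth even solution on \(\R\), with \(W''>0\). The function \(\Phi=W-zW'\) is positive and satisfies \(L_W\Phi=0\). There are \(c_0,\sigma>0\) such that, as \(z\to\infty\), both \(W/z\) and \(W'\) equal \(\ell+O(z^{-\sigma})\), and
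\begin{equation}\label{eq-Phi}
  \Phi=c_0z^{-\mu}\bigl(1+O(z^{-\sigma})\bigr),\qquad \frac{z\Phi'}{\Phi}=-\mu+O(z^{-\sigma}).
\end{equation}
\end{lemma}

In particular \(W\asymp\jz\), \(|W'|<\ell\), and \(W''=-\Phi'/z=O(\jz^{-2-\mu})\).

\subsection{Intermediate and outer variables}
This subsection is only motivation. If \(u\approx W_{\lambda(t)}\), then \(h\approx|\lambda'|\Phi(z)\). In the intermediate region \(\lambda\ll x\ll1\) this gives \(h\approx c_0|\lambda'|\lambda^\mu x^{-\mu}\). In the outer region \(x\asymp1\) a smooth mean convex solution has \(h\asymp1\). Matching the two leads to
\[
  |\lambda'|\asymp\lambda^{-\mu},\qquad h\asymp\rho^{-\mu},\qquad \rho\,\bigl|\cH[u]\bigr|\asymp\rho^{\gamma}.
\]
The last quantity measures, in a scale invariant way, how far \(u\) is from being stationary. The approximation is therefore consistent when \(\gamma>0\).

\section{Barriers}\label{sec-barriers}

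\subsection{Fixing the parameters}
We fix \(F\), \(\beta\) and \(\alpha\) as in the Main Theorem. In this section the constants \(c,C\) depend only on these data and on a parameter \(K\geq1\).

The Jacobi field \(\Phi\) needs a correction term, which we construct in \S\ref{sec-Theta}.

\begin{lemma}\label{lem-Theta}
After decreasing \(\sigma\), there is a smooth even function \(\Theta>0\) with
\[
  L_W\Theta=\jz^{\frac\gamma2-2}\Phi,\qquad \Theta\asymp\jz^{\frac\gamma2}\Phi,\qquad
  \frac{z\Theta'}\Theta=\frac\gamma2-\mu+O(\jz^{-\sigma}).
\]
\end{lemma}

We define
\[
  \Phi_\lambda(x)=\lambda^{-\mu}\Phi(z),\qquad \Theta_\lambda(x)=\lambda^{\frac\gamma2-\mu}\Theta(z).
\]
Then
\begin{equation}\label{eq-scaled}
  \Phi_\lambda\asymp\rho^{-\mu},\qquad \Theta_\lambda\asymp\rho^{\frac\gamma2}\Phi_\lambda,\qquad
  L_{W_\lambda}\Phi_\lambda=0,\qquad L_{W_\lambda}\Theta_\lambda=\rho^{\frac\gamma2-2}\Phi_\lambda .
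\end{equation}
For \(\Omega=\Phi_\lambda\) and for \(\Omega=\Theta_\lambda\) we also have
\begin{equation}\label{eq-derivs}
  \rho|\Omega_x|+\rho^2|\Omega_{xx}|\leq C\Omega,\qquad |\lambda\pd_\lambda\Omega|\leq C\jz^{-\sigma}\Omega .
\end{equation}
For \(z\leq1\) these bounds hold because \(\Phi\) and \(\Theta\) are smooth and positive. For \(z\geq1\) they follow from the expansions of \(z\Phi'/\Phi\) and \(z\Theta'/\Theta\), and from the differential equations for \(\Phi\) and \(\Theta\).

\subsection{Recovering the profile from its mean curvature}
Choose the inner product on \(\R^2\) in which two eigenvectors of \(DV(1,1)\) are orthonormal. Both eigenvalues are less than \(-1\), so there is a ball \(\cU\) centered at \((1,1)\) on which
\begin{equation}\label{eq-contract}
  \bigl\langle V(Y)-V(\tilde Y),\,Y-\tilde Y\bigr\rangle\leq-|Y-\tilde Y|^2 .
\end{equation}
We take \(\cU\) so small that \(\ell/2<u_x<\ell+1\) and \(Q\asymp1\) on \(\cU\). Fix \(Z\geq2\) such that, for \(z\geq Z\), the orbit of \(W\) lies in the concentric ball of half the radius.

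\begin{lemma}\label{lem-profile}
For each \(K\) there is an \(r_0>0\) with the following property. Let \(\lambda,x_1\in(0,r_0]\), and let \(u>0\) be smooth and even on \([-x_1,x_1]\), with \(u(0)=\lambda\). Assume that
\[
  \bigl|\cH[u]\bigr|\leq K\rho^{\gamma-1}
\]
at all points where \(|u_x|\leq\ell+1\). Then for \(0<x\leq x_1\) one has \(0<u_x<\ell+1\) and
\begin{equation}\label{eq-profile}
  \frac{|u-W_\lambda|}\rho+\frac\rho x\,|u_x-W_\lambda'|+\rho\,|u_{xx}-W_\lambda''|\leq C\rho^\gamma .
\end{equation}
Moreover, \(Y\in\cU\) for \(Z\lambda\leq x\leq x_1\).
\end{lemma}

\begin{proof}
We first consider \(z\leq Z\), and put \(w(z)=u(\lambda z)/\lambda\). As long as \(|w-W|\leq\frac12\) and \(|w'-W'|\leq1\), we have \(|\cH[w]|\leq C\lambda^\gamma\). Integration of \eqref{eq-H} gives
\begin{equation}\label{eq-integral}
  \varphi'(w'(z))=z^{-p}\int_0^z\zeta^p\Bigl(\frac{q\,\hphi(w')}w+\cH[w]\Bigr)d\zeta .
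\end{equation}
Subtract the same identity for \(W\). Since \(\varphi''\) has a positive lower bound on bounded intervals,
\[
  |w'-W'|(z)\leq C\int_0^z\bigl(|w'-W'|+|w-W|+\lambda^\gamma\bigr)d\zeta .
\]
By Gronwall's inequality, \(|w-W|+|w'-W'|\leq C\lambda^\gamma z\). If \(r_0\) is small, then our two provisional bounds are never attained. Equation \eqref{eq-H} now gives \(|w''-W''|\leq C\lambda^\gamma\), which proves \eqref{eq-profile} for \(z\leq Z\). Since \(W'\geq cz\) on \([0,Z]\), we also get \(u_x>0\) there.

For \(z\geq Z\) we have \(\rho\asymp x\). Let \(Y_W\) be the orbit of \(W_\lambda\). We have just shown that \(|Y-Y_W|\leq C\lambda^\gamma\) at \(x=Z\lambda\). While \(Y\in\cU\), equations \eqref{eq-system} and \eqref{eq-contract} imply
\[
  \frac d{ds}|Y-Y_W|\leq Cx^\gamma
\]
for almost every \(s\). Hence \(|Y-Y_W|\leq Cx^\gamma\), and for small \(r_0\) the orbit cannot leave \(\cU\). Since \(u=\ell x/Q\) and \(u_x=\ell\Pi(g)\), this bounds the first two terms in \eqref{eq-profile}. The third is then bounded using \eqref{eq-H}.
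\end{proof}

If \(b\) is smooth and even, then the problem
\begin{equation}\label{eq-ivp}
  \cH[u]=b(x),\qquad u(0)=\lambda,\qquad u_x(0)=0
\end{equation}
has a solution near \(x=0\), by the contraction mapping principle applied to \eqref{eq-integral}. The function \(u(|X'|)\) is a \(C^2\) solution of an elliptic equation with smooth coefficients on a ball in \(\R^{p+1}\), so it is smooth. If \(\lambda\leq r_0\) and \(|b|\leq K\rho^{\gamma-1}\) on \([0,r_0]\), then Lemma~\ref{lem-profile} shows that the solution extends to all of \([0,r_0]\).

\subsection{Barriers for the speed}
Let \(u\) solve \eqref{eq-u}, and let \(\lambda(t)=u(0,t)\), so that \(\lambda'=\iota h(0,t)\). We define
\begin{equation}\label{eq-B}
  B^\pm(x,t)=\bigl(1\pm\iota\lambda^{\omega}\bigr)\Phi_\lambda(x)\mp\Theta_\lambda(x),\qquad
  \omega=\frac{\sigma\gamma}{4+4\mu+\gamma}.
\end{equation}
The term \(\Theta_\lambda\) provides the correct sign near the neck. The factor \(1\pm\iota\lambda^\omega\) absorbs the error caused by the motion of the neck when \(z\) is very large.

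\begin{lemma}\label{lem-barrier}
For each \(K\) there is an \(r_0>0\) with the following property. Let \(u\) solve \eqref{eq-u} on \([0,x_1]\times[0,t_1]\), with \(x_1\leq r_0\), \(\lambda(t)\leq r_0\), and
\begin{equation}\label{eq-apriori}
  \frac1{7K}\leq\frac h{\Phi_\lambda}\leq7K .
\end{equation}
Then \(u(\cdot,t)\) satisfies the conclusions of Lemma~\ref{lem-profile}, and
\[
  \tfrac12\Phi_\lambda\leq B^\pm\leq\tfrac32\Phi_\lambda,\qquad \cL B^+>0>\cL B^- .
\]
\end{lemma}

\begin{proof}
Wherever \(|u_x|\leq\ell+1\), equations \eqref{eq-u} and \eqref{eq-apriori} give
\[
  |\cH[u]|\asymp\rho^{-\mu/\alpha}=\rho^{\gamma-1}.
\]
So Lemma~\ref{lem-profile} applies at each time, and \(D\asymp\rho^{1-\mu-\gamma}\). The bounds on \(B^\pm\) follow from \eqref{eq-scaled} if \(r_0\) is small. We estimate the terms in \(\pm\cL B^\pm\) separately.

By \eqref{eq-scaled}, the main term is
\[
  \mp D\,L_{W_\lambda}B^\pm=D\rho^{\frac\gamma2-2}\Phi_\lambda\geq c\,\rho^{-1-\mu-\frac\gamma2}\Phi_\lambda .
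\]

By \eqref{eq-profile}, the coefficients of \(\eta_{xx}\), \(\eta_x\) and \(\eta\) in \(L_u-L_{W_\lambda}\) are bounded by \(C\rho^\gamma\), \(C\rho^{\gamma-1}\) and \(C\rho^{\gamma-2}\), respectively. The singular coefficient \(p\varphi''/x\) is covered by this, because \(|u_x-W_\lambda'|\leq C\rho^{\gamma-1}x\). Using \eqref{eq-derivs} we get
\[
  D\,\bigl|(L_u-L_{W_\lambda})B^\pm\bigr|+\Bigl|\frac{m'}m\,h\,B^\pm_x\Bigr|\leq C\rho^{-1-\mu}\Phi_\lambda .
\]

Finally, \(\lambda'=\iota h(0,t)\) and \eqref{eq-derivs} imply
\begin{equation}\label{eq-time}
  \pm B^\pm_t\geq\frac{h(0,t)}\lambda\bigl(\omega\lambda^\omega-C\jz^{-\sigma}\bigr)\Phi_\lambda .
\end{equation}
If the right hand side is negative, then \(\jz\leq C\lambda^{-\omega/\sigma}\), i.e.~\(\rho\leq C\lambda^{1-\omega/\sigma}\). We chose \(\omega\) so that \((1+\mu)/(1-\omega/\sigma)=1+\mu+\gamma/4\). At such points we therefore have
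\[
  \frac{h(0,t)}\lambda\leq C\lambda^{-1-\mu}\leq C\rho^{-1-\mu-\frac\gamma4}.
\]
Thus \(\pm B_t^\pm\geq-C\rho^{-1-\mu-\gamma/4}\Phi_\lambda\) holds everywhere.

Adding these estimates we find
\[
  \pm\cL B^\pm\geq\rho^{-1-\mu-\frac\gamma2}\bigl(c-C\rho^{\frac\gamma4}-C\rho^{\frac\gamma2}\bigr)\Phi_\lambda ,
\]
which is positive if \(r_0\) is small.
\end{proof}

\begin{corollary}\label{cor-improve}
In the situation of Lemma~\ref{lem-barrier}, assume that
\[
  \frac1{2K}\leq\frac h{\Phi_\lambda}\leq2K
\]
when \(t=0\) and when \(x=x_1\). Then on all of \([0,x_1]\times[0,t_1]\) one has
\begin{equation}\label{eq-improved}
  \frac1{6K}\leq\frac h{\Phi_\lambda}\leq6K .
\end{equation}
\end{corollary}

\begin{proof}
We have \(B^-/(3K)\leq h\leq4KB^+\) when \(t=0\) and when \(x=x_1\). Since \(\cL h=0\), the maximum principle extends these inequalities to the whole domain. No boundary condition is needed at \(x=0\): there \(L_u\eta=(p+1)\varphi''(0)\eta_{xx}+q\hphi(0)\eta/u^2\) for even \(\eta\), so \(x=0\) behaves as an interior point. Now use \(\frac12\Phi_\lambda\leq B^\pm\leq\frac32\Phi_\lambda\).
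\end{proof}

\section{Existence of a smooth solution}\label{sec-existence}

\subsection{Outline of the existence proof}
We first prove one \emph{a priori} estimate for closed solutions that start with a small neck. We then use it twice. With \(\iota=-1\) it shows that the neck closes in finite time, before any other singularity can form. With \(\iota=+1\), and with \(X'\) and \(X''\) exchanged, it controls a sequence of solutions whose limit continues the flow.

\subsection{Short time existence and local regularity}
Equation \eqref{eq-flow} is parabolic when \(H_F>0\). Every smooth closed mean convex hypersurface therefore has a unique smooth evolution for a short time, and by uniqueness the symmetry is preserved. We will need the following consequence of standard parabolic theory.

\begin{lemma}\label{lem-reg}
Let a solution of \eqref{eq-flow} be given, for \(0\leq t\leq t_1\), as a graph \(X+w(X,t)N(X)\) over a fixed piece of hypersurface, where \(N\) is a fixed smooth vector field. Assume that the graph is uniformly transverse to \(N\), that \(w(\cdot,t)\) is bounded in \(C^2\), and that \(H_F\) lies between two positive constants.

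Then all derivatives of \(w\) are bounded on interior subdomains, for \(t\) bounded away from \(0\). The bounds hold up to \(t=0\) if they are allowed to depend on local bounds for the derivatives of \(w(\cdot,0)\). They do not depend on \(t_1\).
\end{lemma}

\begin{proof}
The function \(w_t\) is bounded and satisfies a linear uniformly parabolic equation with bounded coefficients. By the Krylov--Safonov estimate \cite{Li} it is H\"older continuous in the interior, and this holds up to \(t=0\) if its initial values are smooth. It follows from \eqref{eq-flow} that \(H_F\) is H\"older continuous.

Since \(H_F\) is a quasilinear elliptic operator, the elliptic Schauder estimate bounds \(w(\cdot,t)\) in \(C^{2,a}\) for some \(a>0\). Interpolation with the bound on \(w_t\) shows that \(D^2w\) is also H\"older continuous in time. We may now differentiate the equation and apply the parabolic Schauder estimates \cite{Li} repeatedly.
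\end{proof}

\subsection{Solutions with a small neck}

\begin{proposition}\label{prop-main}
Let \(M_*\) be a compact hypersurface that is smooth, embedded and mean convex away from the origin. Let \(M^j\) be smooth closed embedded mean convex hypersurfaces that converge smoothly to \(M_*\) on compact subsets of \(\R^{n+1}\setminus\{0\}\). Assume that in a fixed ball \(B_{r_1}\) each \(M^j\) is the graph of an even function \(u_j\), that \(\lambda_j=u_j(0)\to0\), that the sign \(\iota\) does not depend on \(j\), and that the speed satisfies
\[
  K^{-1}\Phi_{\lambda_j}\leq h\leq K\Phi_{\lambda_j}
\]
on this graph. Then there are \(r,t_1>0\) such that the following holds for all large \(j\).
\begin{enumerate}
\item[(a)] If \(\iota=+1\), then the solution \(M^j_t\) with initial value \(M^j\) exists for \(0\leq t<t_1\). If \(\iota=-1\), then it exists on an interval \([0,T_j)\), and \(\lambda(t)\to0\) as \(t\nearrow T_j<\infty\).
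\item[(b)] On this interval \(M^j_t\) is embedded. It consists of a graph over \(0\leq x\leq2r\), which satisfies \eqref{eq-profile} and \eqref{eq-improved}, and of a part that lies outside \(B_r\). Furthermore \(\lambda(t)<r\) and
\begin{equation}\label{eq-rate}
  \frac{1+\mu}{6K}\leq\iota\,\frac d{dt}\lambda^{1+\mu}\leq6K(1+\mu).
\end{equation}
\item[(c)] Outside any fixed neighborhood of the origin, the curvature and all its derivatives are bounded, and \(H_F\) has a positive lower bound, uniformly in \(j\) and \(t\).
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-profile} we may decrease \(r_1\) so that \(M_*\cap B_{r_1}\) is the graph of a function \(u_*\) with slope in \([\ell/2,\ell+1]\). Choose \(r\) so small that \(2r\leq r_0\), with \(r_0\) as in Lemma~\ref{lem-barrier}, and so that \((2\ell+5)r<r_1/2\).

For \(0<a\leq2r\), let \(\Sigma_a\) be what remains of \(M_*\) after removing the graph over \(x<a\). Choose a smooth invariant vector field \(N\) along \(M_*\setminus\{0\}\) that is transverse to \(M_*\) and equals \((0,X''/|X''|)\) in \(B_{3r_1/4}\). Fix \(\delta>0\) so small that all graphs \(X+wN\) over \(\Sigma_r\) with \(\|w\|_{C^2}\leq\delta\) are embedded, are uniformly transverse to \(N\), have \(H_F\) between two positive constants, and avoid the set \(\{|X'|<r\}\cap B_{r_1/2}\).

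Let \([0,t^*)\) be the largest subinterval of \([0,t_1)\) on which the following hold:
\begin{itemize}
\item \(M^j_t\) is smooth, and is the union of a graph \(u\) over \([0,2r]\) and a graph \(w\) over \(\Sigma_r\), with \(w=u-u_*\) on the overlap;
\item \(\lambda<r\), \(\|w\|_{C^2(\Sigma_r)}<\delta\), and \eqref{eq-apriori} holds strictly on \([0,2r]\).
\end{itemize}
For large \(j\) we have \(t^*>0\). These conditions imply that \(M^j_t\) is embedded. We will improve all three inequalities, for a choice of \(t_1\) that does not depend on \(j\).

\emph{The neck.} Since \(\Phi(0)=1\), inequality \eqref{eq-apriori} at \(x=0\) gives
\[
  \lambda(t)^{1+\mu}\leq\lambda_j^{1+\mu}+7K(1+\mu)t .
\]
We can thus make \(\lambda/r\) as small as we like by taking \(t_1\) small and \(j\) large. By \eqref{eq-Phi} we may then assume that \(\lambda\leq r/2\), and that
\[
  \frac34\leq\frac{\Phi_{\lambda(t)}}{\Phi_{\lambda_j}}\leq\frac43\qquad\text{on }[r,2r].
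\]

\emph{The outer region.} By Lemma~\ref{lem-barrier}, on \([r/2,2r]\) the function \(u\) is bounded in \(C^2\) and \(H_F\) lies between two positive constants. Hence Lemma~\ref{lem-reg} applies to \(w\) on the larger domain \(\Sigma_{r/2}\). The initial data converge smoothly there, so
\[
  \|w(\cdot,t)-w(\cdot,0)\|_{C^2(\Sigma_r)}+\sup_{r\leq x\leq2r}|h(x,t)-h(x,0)|\leq Ct ,
\]
with \(C\) independent of \(j\). For small \(t_1\) and large \(j\) we conclude that \(\|w\|_{C^2(\Sigma_r)}\leq\delta/2\), and that \(\frac23\leq h(x,t)/h(x,0)\leq\frac32\) on \([r,2r]\). In particular,
\[
  \frac1{2K}\leq\frac h{\Phi_\lambda}\leq2K\qquad\text{at }x=2r .\]

\emph{The inner and intermediate regions.} Corollary~\ref{cor-improve} now yields \eqref{eq-improved} on \([0,2r]\). Evaluating it at \(x=0\) gives \eqref{eq-rate}.

Suppose that \(\lambda\) has a positive lower bound on \([0,t^*)\). By \eqref{eq-profile} the curvature is then bounded, and \(H_F\) stays in a compact subset of \((0,\infty)\). By Lemma~\ref{lem-reg} the solution extends smoothly beyond \(t^*\). All our inequalities remain strict, so \(t^*=t_1\).

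If \(\iota=+1\), then \(\lambda\) is increasing, and hence \(t^*=t_1\). If \(\iota=-1\), then \eqref{eq-rate} gives \(t^*\leq6K\lambda_j^{1+\mu}<t_1\) for large \(j\). In this case \(\lambda\) must tend to zero as \(t\nearrow T_j:=t^*\). This proves (a) and (b). Part (c) follows from \eqref{eq-profile}, \eqref{eq-improved}, the bound on \(w\), and Lemma~\ref{lem-reg}.
\end{proof}

\subsection{The solution before the singular time}\label{sec-before}
For small \(\lambda>0\) let \(u_\lambda\) be the solution of \eqref{eq-ivp} with
\[
  b(x)=-\sgn(\alpha)\,(\lambda^2+x^2)^{\frac{\gamma-1}2}.
\]
It is defined on an interval \([0,r_0]\) that does not depend on \(\lambda\). It has \(\iota=-1\), and its speed is \(h=m(u_\lambda')\rho^{-\mu}\asymp\Phi_\lambda\), uniformly in \(\lambda\). By Lemma~\ref{lem-profile} and the differential equation, there is a sequence \(\lambda_j\to0\) along which \(u_{\lambda_j}\) converges smoothly on compact subsets of \((0,r_0]\). The limit \(u_*\) is increasing, satisfies \(u_*(0+)=0\), and has \(\cH[u_*]=-\sgn(\alpha)x^{\gamma-1}\).

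Consider the region
\[
  \{|X''|\leq u_*(|X'|)\}\quad\text{if }\alpha>0,\qquad
  \{|X''|\geq u_*(|X'|)\}\quad\text{if }\alpha<0 .
\]
Its boundary is mean convex away from the origin. We intersect it with the ball \(B_{r_0}\), whose boundary is also mean convex. In the \((|X'|,|X''|)\)-quadrant the resulting region has one convex corner away from the axes.

Near this corner \(H_F=a_1k+a_2\), where \(k\) is the curvature of the profile curve, and where \(a_1>0\) and \(a_2\) are continuous functions of the position and the tangent. If we replace the corner by a sufficiently small circular arc, then we get a \(C^{1,1}\) curve on which \(H_F\) has a positive lower bound almost everywhere. Since \(H_F\) is affine in \(k\), it remains positive after we mollify near the two ends of the arc. This defines \(M_*\).

To obtain \(M^j\), fix a small \(r_2>0\). Replace \(u_*\) by \(u_{\lambda_j}\) on \([0,r_2]\), and interpolate between the two on \([r_2,2r_2]\) with a fixed cutoff function. For large \(j\) these hypersurfaces satisfy the assumptions of Proposition~\ref{prop-main}, with \(\iota=-1\). We fix one such \(j\) and set
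\[
  T=T_j,\qquad M_t=M^j_t\quad(0\leq t<T).
\]

By Proposition~\ref{prop-main}(c), \(M_t\) converges smoothly away from the origin as \(t\nearrow T\). The limit \(M_T\) is embedded and mean convex away from the origin. Letting \(\lambda\to0\) in \eqref{eq-profile} and \eqref{eq-improved}, we see that near the origin it is the graph of a function \(u_T\) with
\begin{equation}\label{eq-uT}
  \Bigl|\frac{u_T}x-\ell\Bigr|+|u_T'-\ell|\leq Cx^\gamma,\qquad \bigl|\cH[u_T]\bigr|\asymp x^{\gamma-1}.
\end{equation}

\subsection{The solution after the singular time}\label{sec-after}
By \eqref{eq-uT} we can also write \(M_T\) near the origin as \(|X'|=v_*(y)\), where \(y=|X''|\) and \(v_*=u_T^{-1}\). In this subsection we exchange the roles of \(X'\) and \(X''\). Thus \(\cH\), \(V\), \(E\), \(\cU\), \(Z\), \(\Phi\) and \(\rho\) now refer to graphs over \(X''\). All previous results remain valid, with the same \(\mu\) and \(\gamma\), because admissibility is a symmetric condition. Since \(u\) was decreasing in time, the graph \(v_*\) has \(\iota=+1\).

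Let \(b_*=\cH[v_*]\). By \eqref{eq-uT} we have \(|b_*|\asymp y^{\gamma-1}\). Choose a smooth even cutoff function \(0\leq\psi\leq1\), with \(\psi=1\) on \([0,1]\) and \(\psi=0\) on \([2,\infty)\), and define
\[
  b_\lambda(y)=\sgn(\alpha)\,\psi(y/\lambda)\,\lambda^{\gamma-1}+\bigl(1-\psi(y/\lambda)\bigr)b_*(y).
\]
This function is smooth and even, has the same sign as \(b_*\), and satisfies \(|b_\lambda|\asymp\rho^{\gamma-1}\). Let \(v_\lambda\) solve \eqref{eq-ivp} with \(b=b_\lambda\). It is defined on a fixed interval \([0,r_0]\), and its speed satisfies \(h\asymp\Phi_\lambda\), uniformly in \(\lambda\).

\begin{lemma}\label{lem-converge}
If \(r_0\) is small, then \(v_\lambda\to v_*\) smoothly on compact subsets of \((0,r_0]\) as \(\lambda\to0\).
\end{lemma}

\begin{proof}
For \(Z\lambda\leq y\leq r_0\) the orbits \(Y_\lambda\) and \(Y_*\) of \(v_\lambda\) and \(v_*\) both lie in \(\cU\), by Lemma~\ref{lem-profile} and \eqref{eq-uT}. There they solve the same equation
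\[
  Y_s=V(Y)+y\,b_*(y)\,E(Y).
\]
The last term has Lipschitz constant at most \(Cy^\gamma\leq\frac12\) in \(Y\). It follows from \eqref{eq-contract} that
\[
  |Y_\lambda-Y_*|\leq C(\lambda/y)^{1/2}.
\]
Convergence of the higher derivatives follows from the differential equation.
\end{proof}

As in \S\ref{sec-before}, we choose \(\lambda_j\to0\) and glue \(v_{\lambda_j}\) into \(M_T\) with a fixed cutoff function. The resulting hypersurfaces satisfy the assumptions of Proposition~\ref{prop-main}, with \(M_*=M_T\) and \(\iota=+1\). We let them evolve starting at time \(T\). They exist for \(T\leq t<T+t_1\), and by \eqref{eq-rate} their neck radii satisfy
\[
  \lambda(t)^{1+\mu}-\lambda_j^{1+\mu}\asymp t-T ,
\]
uniformly in \(j\).

For \(t-T\) bounded away from zero, \eqref{eq-profile}, \eqref{eq-improved} and Lemma~\ref{lem-reg} give uniform bounds for all derivatives, also near the neck. Away from the origin such bounds hold up to \(t=T\). A subsequence therefore converges to a smooth solution \(M_t\), \(T<t\leq T':=T+t_1/2\). This solution is embedded and mean convex, and it converges smoothly to \(M_T\) away from the origin as \(t\searrow T\). It satisfies \eqref{eq-profile}, \eqref{eq-improved}, and \(\lambda(t)^{1+\mu}\asymp t-T\).

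\section{Curvature near the singularity}\label{sec-curvature}

\subsection{Proof of the Main Theorem}
Let \(M_t\), \(0\leq t\leq T'\), be the family constructed in \S\S\ref{sec-before}--\ref{sec-after}. Away from the origin it is smooth up to \(t=T\) from both sides. The equation determines all time derivatives at \(t=T\) in terms of \(M_T\), so the family is smooth across \(t=T\) there. The tangent cone of \(M_T\) is \(\cC\) by \eqref{eq-uT}. This proves (i).

We prove (ii)--(iv) for \(t<T\). The argument for \(t>T\) is the same after exchanging \(X'\) and \(X''\).

Since \(u_x>0\) for \(x>0\), and since the outer part of \(M_t\) lies outside \(B_r\), the neck radius \(u(0,t)\) equals \(\dist(0,M_t)\). It is attained exactly at \(x=0\). Its rate of decay follows by integrating \eqref{eq-rate}.

The principal curvatures of the graph are, up to a common sign,
\[
  -\frac{u_{xx}}{(1+u_x^2)^{3/2}},\qquad
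  -\frac{u_x}{x\sqrt{1+u_x^2}},\qquad
  \frac1{u\sqrt{1+u_x^2}},
\]
with multiplicities \(1\), \(p\) and \(q\). By \eqref{eq-profile} they are bounded by \(C/\rho\). At \(x=0\) they equal
\begin{equation}\label{eq-tip}
  -\frac{W''(0)+O(\lambda^\gamma)}\lambda\quad(p+1\text{ times}),\qquad \frac1\lambda\quad(q\text{ times}).
\end{equation}
Since \(W''(0)>0\), curvatures of both signs and of size \(1/\lambda\) occur at the neck.

On the graph we have \(|X|\asymp\rho\), so \eqref{eq-improved} gives \(H_F\asymp|X|^{-\mu/\alpha}\). On the outer part \(|A|\leq C\) and \(H_F\asymp1\). This proves (ii). At the neck \(H_F\asymp\lambda^{\gamma-1}\), which together with \eqref{eq-tip} proves (iv).

Finally, \eqref{eq-profile} shows that \(\lambda^{-1}u(\lambda z,t)\to W(z)\) in \(C^2_{\rm loc}\). The graph of \(W\) is non-convex by \eqref{eq-tip}. Since \((W/z)'=-\Phi/z^2<0\) and \(W/z\to\ell\), it lies in \(\{|X''|>\ell|X'|\}\) and is asymptotic to \(\cC\). The limit for \(t\searrow T\) lies on the other side of \(\cC\). This proves (iii).

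To identify the topology, we look at the end points of the profile curve. Its outer end lies on the \(|X'|\)-axis if \(\alpha>0\), and on the \(|X''|\)-axis if \(\alpha<0\). Its inner end lies on the \(|X''|\)-axis for \(t<T\), and on the \(|X'|\)-axis for \(t>T\). This gives the stated diffeomorphism types. \qed

\subsection{Proof of the corollaries}
For Corollary~\ref{cor-aniso} we take \(\alpha=1\) and a norm from Lemma~\ref{lem-examples}(a) or (b). Since \(\mu<1\), the Main Theorem applies. The rates follow from (ii). By (iv), the bound \(|A|\leq CH_F\) fails, and the inequality \(A_{\min}\geq-\eta H_F-C\) fails for all \(\eta\) and \(C\).

By \eqref{eq-tip}, a ball that touches \(M_t\) at the neck from either side has radius at most \(C\lambda\). On the other hand, \(1/H_F\asymp\lambda^\mu\gg\lambda\) there. Hence noncollapsing fails on both sides.

The arrival time \(\tau\), defined by \(X\in M_{\tau(X)}\), satisfies
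\[
  \tau(0)-\tau(0,X'')\asymp|X''|^{1+\mu}
\]
for small \(X''\). It is therefore neither twice differentiable at the origin nor of class \(C^{1,a}\) with \(a>\mu\).

For Corollaries~\ref{cor-power} and~\ref{cor-imcf} we write \(n-1=p+q\) with \(p,q\geq3\) and use Lemma~\ref{lem-examples}(c). If \(\alpha>\mu_n\), then \(\gamma>0\), and (iv) applies. If \(\alpha=-1\), then \(\gamma=1+\mu_n>0\), and (ii) gives \(H\asymp|X|^{\mu_n}\leq C\) together with the stated rate for \(|A|\). \qed

\section{Appendix}

\subsection{The Alencar solution for \(F\): proof of Lemma~\ref{lem-W}}\label{sec-alencar}
We have
\[
  DV(1,1)=\begin{pmatrix}-(n-1)&n-1\\-\kappa&-1\end{pmatrix}.
\]
The number \(-1-\mu\) is an eigenvalue exactly when \(\mu\) solves \eqref{eq-mu}. The vector \((1,\vartheta)\) is an eigenvector, with eigenvalue \(-(n-1)(1-\vartheta)\), exactly when
\[
  (n-1)\vartheta(1-\vartheta)-\vartheta-\kappa=0 .
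\]
The left hand side is negative at \(\vartheta=0\) and at \(\vartheta=1\). Dividing \eqref{eq-adm} by \(1-g\) and letting \(g\to1\), we see that it is positive at \(\vartheta=\theta\). Hence there are two roots \(0<\vartheta_-<\theta<\vartheta_+<1\).

It follows that \eqref{eq-mu} has distinct real roots. They are positive because their sum and product are. The smaller root satisfies
\begin{equation}\label{eq-eigen}
  1+\mu=(n-1)(1-\vartheta_+),\qquad \kappa=\mu\vartheta_+ .
\end{equation}

Let \(W\) be the local solution of \eqref{eq-ivp} with \(b=0\) and \(\lambda=1\). Then
\[
  (p+1)\varphi''(0)W''(0)=q\varphi(0),
\]
so that \(W''(0)>0\) and \(g/Q\to p/(p+1)\) as \(z\to0\). For small \(z\) the orbit of \(W\) therefore lies in
\[
  \cR=\{(g,Q): 0<g<Q<g^\theta<1\}.
\]
On the lower boundary \(Q=g\) we have \(g_s=0<Q_s\). On the upper boundary \(Q=g^\theta\) we have, by \eqref{eq-adm},
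\[
  \frac d{ds}\log\frac Q{g^\theta}=1-g^\theta\Pi-\theta(p+qg\Pi)(g^{\theta-1}-1)<0 .
\]
Thus the orbit stays in \(\cR\), and \(W\) is defined for all \(z\). In \(\cR\) both \(g\) and \(Q\) increase, so the orbit converges to \((1,1)\). We also get \(W''>0\) and \(\Phi=W(1-\Pi Q)>0\). The identity \(L_W\Phi=0\) follows by differentiating \(\cH[W_\lambda]=0\) with respect to \(\lambda\).

To find the asymptotics, write
\[
  (1-g,1-Q)=y_+(1,\vartheta_+)+y_-(1,\vartheta_-).
\]
In \(\cR\) we have \(\theta\leq(1-Q)/(1-g)\leq1\). Since \(\theta>\vartheta_-\), this implies \(y_+>0\) and \(|y_-|\leq Cy_+\). Hence
\[
  (\log y_+)_s=-(1+\mu)+O(y_+).
\]
The error term decays exponentially in \(s\). Integrating this equation, and applying the variation of constants formula to \(y_-\), we find \(c_1,\sigma>0\) with
\[
  (1-g,1-Q)=c_1z^{-1-\mu}\bigl((1,\vartheta_+)+O(z^{-\sigma})\bigr).
\]
We may take \(\sigma\leq1\). Since \(W=\ell z/Q\), \(W'=\ell\Pi(g)\), and \(z\Phi'=-z^2W''=-\ell z\Pi'(g)g_s\), we obtain
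\begin{align*}
  \Phi&=\ell c_1(\kappa+\vartheta_+)\,z^{-\mu}\bigl(1+O(z^{-\sigma})\bigr),\\
  z\Phi'&=-\ell c_1\kappa(n-1)(1-\vartheta_+)\,z^{-\mu}\bigl(1+O(z^{-\sigma})\bigr).
\end{align*}
By \eqref{eq-eigen} the ratio of the two leading coefficients is \(-\mu\). This proves \eqref{eq-Phi}. \qed

\subsection{Proof of Lemma~\ref{lem-Theta}}\label{sec-Theta}
Let \(J=z^pW^q\Phi^2\). From \eqref{eq-L} and \(L_W\Phi=0\) one finds, for any function \(\chi\),
\[
  L_W(\Phi\chi)=\frac\Phi J\bigl(J\,\varphi''(W')\,\chi'\bigr)' .
\]
We define \(\Theta=\Phi\chi\), where \(\chi(0)=1\) and
\[
  \chi'(z)=\frac1{J(z)\,\varphi''(W'(z))}\int_0^zJ(\zeta)\langle\zeta\rangle^{\frac\gamma2-2}\,d\zeta .
\]
Then \(\chi\) is smooth, even and positive, and \(L_W\Theta=\jz^{\frac\gamma2-2}\Phi\).

Decrease \(\sigma\) so that \(\sigma<\gamma/2\). By Lemma~\ref{lem-W}, \(J\) is a positive multiple of \(z^{n-1-2\mu}(1+O(z^{-\sigma}))\) for large \(z\), and \(n-2-2\mu>0\). It follows that for some \(c_2>0\)
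\[
  z\chi'=c_2z^{\frac\gamma2}\bigl(1+O(z^{-\sigma})\bigr),\qquad
  \chi=\frac{2c_2}\gamma z^{\frac\gamma2}\bigl(1+O(z^{-\sigma})\bigr).
\]
Together with \eqref{eq-Phi} this gives the remaining assertions. \qed

\subsection{Admissible norms: proof of Lemma~\ref{lem-examples}}\label{sec-examples}
If \(F(\xi)=f(|\xi'|,|\xi''|)\), then away from the axes the eigenvalues of \(D^2F\) are those of \(D^2f\), together with \(\pd_1f/|\xi'|\) and \(\pd_2f/|\xi''|\). On the axes these quotients extend continuously by \(\pd_1^2f\) and \(\pd_2^2f\). Hence a smooth \(F\) of this form is a uniformly elliptic norm whenever \(f\) is.

\subsubsection*{Norms with small exponent}
Given \(\mu\in(0,\frac1{20}]\), let \(\kappa=\mu(n-2-\mu)/(n-1)\), so that \(0<\kappa\leq\frac1{20}\). Choose a smooth function \(\Pi\) on \((0,\infty)\), with \(\Pi'>0\) and \(\Pi(1/g)=1/\Pi(g)\), such that
\[
  \Pi(g)=g^\kappa\ \text{ on }[\tfrac1{10},10],\qquad
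  \Pi(g)=g\ \text{ for very small and very large }g .
\]
Extend it to an odd function, let \(G=\Pi^{-1}\), and define
\[
  \varphi(P)=\exp\int_0^P\frac{qG(\zeta)}{p+q\zeta G(\zeta)}\,d\zeta,\qquad f(a,b)=|b|\,\varphi(a/b).
\]
Then \(\hphi=p\varphi/(p+qPG)>0\) and \(p\varphi'/(q\hphi)=G\). Thus \(\ell=1\), and \(\varphi''>0\) by \eqref{eq-Gprime}. Near each axis \(f\) is a constant multiple of \(\sqrt{qa^2+pb^2}\). Therefore \(F\) is smooth and uniformly elliptic.

We verify \eqref{eq-adm} with \(\theta=\frac14\), using only \(p,q\geq1\). Since \(\Pi^*=\Pi\), this covers both sides of the cone. For \(g\leq\frac1{10}\) the left hand side of \eqref{eq-adm} is at least \(\frac14(10^{3/4}-1)-1>0.1\).

For \(\frac1{10}\leq g<1\) put \(y=g^{1/4}\). By the inequality of arithmetic and geometric means, the first term in \eqref{eq-adm} is at least
\[
  \frac{(1+y^{4+4\kappa})(1+y+y^2)}{4y^3}\,(1-y)\geq\frac32\,y^{2\kappa}(1-y)\geq1.4\,(1-y).
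\]
The second term satisfies
\[
  1-y^{1+4\kappa}\leq(1+4\kappa)(1-y)\leq1.2\,(1-y).
\]
Since \(1-y\geq\frac14(1-g)\), this proves \eqref{eq-adm}. The exponent is \(\mu\), because \(\mu<\frac12\leq\frac{n-2}2\).

\subsubsection*{Small anisotropies}
For \(F_\varepsilon\) we have \(f(\cos t,\sin t)=f_0(t):=1+\varepsilon\cos^22t\), and
\[
  f_0+f_0''=1+\frac\varepsilon2-\frac{15\varepsilon}2\cos4t .
\]
This is positive for \(0<\varepsilon<\frac17\), so \(F_\varepsilon\) is uniformly elliptic.

The functions \(\Pi\) and \(\Pi^*\) depend on \(p\) and \(q\) only through the ratio \(p/q\), and they depend on it continuously in \(C^1([0,1])\). If \(p=q\), then \(\ell=1\) and \(\hphi(1)=\frac12\varphi(1)\), so that \eqref{eq-Gprime} gives
\[
  \kappa=\frac1{G'(1)}=\frac{f_0}{f_0+f_0''}\Big|_{t=\pi/4}=\frac1{1+8\varepsilon}.
\]
Consequently, if \(|p-q|\leq1\) and \(n\to\infty\), then \(\kappa\to1/(1+8\varepsilon)\), and \(\Pi\) and \(\Pi^*\) have a common Lipschitz constant \(\Lambda\) on \([0,1]\).

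Take \(\theta=\frac12\). The first term in \eqref{eq-adm} is at least \(\frac p4(1-g)\), and the second is at most \((1+\Lambda)(1-g)\). Thus \eqref{eq-adm} holds for large \(n\), and so does the corresponding inequality for \(\Pi^*\). By \eqref{eq-mu}, the smaller root \(\mu\) has the same limit as \(\kappa\).

\subsubsection*{The Euclidean norm}
Here \(G(P)=pP/q\), so that \(\Pi(g)=\Pi^*(g)=g\) and \(\kappa=1\). This gives \eqref{eq-mun}. Take \(\theta=\frac25\) and put \(y=g^{1/5}\). For \(p,q\geq3\) the left hand side of \eqref{eq-adm} is at least
\[
  \frac{1-y}{5y^3}\Bigl\{6\sum_{k=4}^6S_k-5\Bigl(\frac{S_0}2+\sum_{k=1}^3S_k\Bigr)\Bigr\},
  \qquad S_k=y^{6-k}+y^{6+k}.
\]
Since \(S_k\) increases with \(k\), the expression in braces is at least \(\frac12S_4\geq\frac12y^2\). The left hand side of \eqref{eq-adm} is therefore at least \((1-y)/10\geq(1-g)/50\). \qed

\end{document}
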